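# Square-root cancellation in the hyperbolic circle problem outside a set of positive codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma=PSL_2(\mathbf Z)$. The number of points of an orbit $\Gamma w$ in the hyperbolic disc of radius $R$ around $z$ is conjectured to differ from its main term by $O(e^{(1/2+\epsilon)R})$. Selberg's exponent $2/3$ is the best known for all $z,w$, and Chatzakos and Dimakis recently obtained the conjectured exponent for almost every pair. We show that the pairs violating the conjecture form a set of Hausdorff dimension at most $4-\frac1{500}$. The proof combines the square function estimate for the cone with a rigidity property of operators that commute with the Hecke operators. We also prove the conjecture almost everywhere on the product of any two smooth arcs.

2020 Mathematics Subject Classification: 11F72, 42B37.

## 1. Introduction

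**1.1. Statement of the main result.** Let $\mathbb H$ be the upper half plane with hyperbolic distance $d$, and let $\Gamma=PSL_2(\mathbf Z)$. For $z,w\in\mathbb H$ and $X>2$ put
$$E(z,w,X):=\left|\{\gamma\in\Gamma:\ 2\cosh d(z,\gamma w)\le X\}\right|-3X .$$
Selberg showed that $E(z,w,X)\ll_{z,w}X^{2/3}$, see [I], Theorem 12.1. The main conjecture of the subject is that
$$E(z,w,X)\ll_{z,w,\epsilon}X^{1/2+\epsilon}\quad\text{for every }\epsilon>0. \tag{1.1}$$
By [Ph-R] the exponent $1/2$ cannot be lowered in general.

**THEOREM 1.1.** *The set of pairs $(z,w)\in\mathbb H\times\mathbb H$ for which (1.1) fails has Hausdorff dimension at most $4-\frac1{500}$.*

A much shorter argument treats product sets of dimension two.

**THEOREM 1.2.** *Let $\nu_1,\nu_2$ be compactly supported measures on $\mathbb H$ giving mass $O(r)$ to every disc of radius $r$, for example arc length on two smooth arcs. Then for $X\ge3$
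$$\Big\|\sup_{2<Y\le X}|E(z,w,Y)|\Big\|_{L^2(\nu_1\times\nu_2)}\ll X^{1/2}(\log X)^{3/2},$$
and (1.1) holds for $\nu_1\times\nu_2$-almost every pair.*

**REMARK 1.1.** The closest earlier result is that of Chatzakos and Dimakis [C-D]: (1.1) holds for every $w$ and almost every $z$. They prove it for cocompact groups and indicate the changes for cofinite groups; see also [V]. Their method shows that $X^{1/2+\epsilon}$ is exceeded, in a dyadic range of $X$, on a set of measure at most about $X^{-2\epsilon}$. This leaves no codimension as $\epsilon\to0$. Theorem 1.1 and Eilenberg's inequality imply that for almost every $w$ the exceptional $z$ form a set of dimension at most $2-\frac1{500}$.

**REMARK 1.2.** On the diagonal $z=w$, Petridis and Risager [P-R] obtained the exponent $7/12$ for local averages. Biró [B1] obtained $9/14$ for the local square mean, with a conditional improvement in [B2]. For Heegner points of different discriminants, a power of $\log X$ is saved over Selberg's bound in [C-C-L-R].

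**REMARK 1.3.** We do not settle the pointwise problem. Our theorems say nothing about a prescribed pair or about the diagonal. The constant $1/500$ has not been optimized.

**1.2. Outline of the proof.** By spectral theory we have to bound
$$K(z,w,\rho)=\sum_{T\le t_\varphi<2T}\chi(\varphi)e^{i\rho t_\varphi}\varphi(z)\overline{\varphi(w)}+\text{(continuous spectrum)}$$
by $T^{3/2+\eta}$, simultaneously for all $|\rho|\le2$. Since $T$ can be a very small power of $X$, we use only $|\chi|\le 1$. The exceptional set must have a codimension that does not depend on $\eta$.

The kernel $K$ extends to a function on $\mathbf R^3\times\mathbf R^3$ solving the flat wave equation in each variable. We expand it in wave packets, with a coefficient matrix $U$. The theorem of Guth, Wang and Zhang [G-W-Z], followed by an overlap estimate in the manner of [M-S-S], gives exactly the bound $T^{3/2}$. It gains a power of $T$ when the entries of $U$ are small.

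The entries need not be small: $K$ may be the kernel of a Hecke operator. We show that this is essentially the only obstruction. We write $\chi$ as a combination of Hecke operators of degree up to about $T$, with coefficients depending on the Laplacian. This is related to the amplification of [I-S] and [M] and to the theta lifts of [K-N-S]. Each entry of $U$ is then bounded by a sum of one fixed $\ell^2$-function over a planar projection of part of the lattice $\mathbf Z^4$. If the sum is large, and this is not due to short matrices, then two short lattice vectors project to popular differences of that function. This can happen in only a few rows of $U$. The short matrices are treated by elementary geometry.

**1.3. Structure of the paper.** Section 2 contains the wave packet expansion and the $L^4$ estimate. In Section 3 we bound the coefficients by sums over integer matrices, and in Section 4 we count the rows in which these sums can be large. Section 5 deals with short matrices. Both theorems are deduced in Section 6.

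## 2. Spectral kernels and wave packets

**2.1. Notation and quoted results.** The symbol $\int\cdots d\varphi$ denotes the sum over an orthonormal basis of even and odd Hecke–Maass cusp forms, plus $\frac1{2\pi}\int_0^\infty\cdots dt$ over the Eisenstein series on the critical line. The Laplace eigenvalue of $\varphi$ is $\frac14+t_\varphi^2$. Matrices of negative determinant act on $\mathbb H$ through $\bar z$, so the Hecke eigenvalues $\lambda_\varphi(h)$ are defined for all $h\ne0$.

We use the following standard facts, see [I]. On compact sets
$$\int_{t_\varphi\le T}|\varphi(z)|^2d\varphi\ll T^2\qquad(T\ge1). \tag{2.1}$$
An Eisenstein series has $\lambda_\varphi(h)\ll|h|^\epsilon$. By the Maass–Selberg relation its $L^2$-norm on a compact set is $O(t_\varphi^\epsilon)$ for $t_\varphi\ge1$. A cusp form has the expansion
$$\varphi(z)=c_\varphi\sum_{h\ne0}\lambda_\varphi(h)\sqrt y\,\cosh(\pi t_\varphi/2)K_{it_\varphi}(2\pi|h|y)e^{2\pi ihx}, \tag{2.2}$$
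where $c_\varphi\neq0$, and $\sum_{t_\varphi\le T}|c_\varphi|^2\ll T^2$ by [K].

Let $\Phi_t$ be the spherical function. Let $g(t)=\int k(r)e^{irt}dr$ with $k$ smooth and supported in $[-R,R]$, and let $H(t)=g(t)+g(-t)$. Applying a Hecke operator to the pre-trace formula gives
$$\int\lambda_\varphi(h)H(t_\varphi)\varphi(z)\overline{\varphi(w)}d\varphi+\frac{3\sigma_1(|h|)}{\pi\sqrt{|h|}}H\Big(\frac i2\Big)=\frac1{4\pi\sqrt{|h|}}\sum_{\det m=h}\int_{\mathbf R}g(t)\Phi_t(z,mw)\,t\tanh(\pi t)dt. \tag{2.3}$$
Here $m$ runs over integer matrices, and the terms with $d(z,mw)>R$ vanish. We write $\bar m$ for the adjugate of $m$.

Until the end of Subsection 6.1 we fix a compact set $\Omega\subset\mathbb H$, a number $0<\eta<10^{-4}$, and an $\epsilon>0$ small in terms of $\eta$. Let $T$ be large and $\Lambda=T^\epsilon$. We write $A\lessapprox B$ if $A\ll\Lambda^CB$ with an absolute constant $C$. A quantity is *negligible* if it is $O_A(T^{-A})$ for every $A$, with rapid decay in any unbounded variables. Let $\chi$ be a measurable function on the spectrum, supported in $T\le t_\varphi<2T$, with $|\chi|\le1$. Put
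$$K(z,w,\rho):=\int\chi(\varphi)e^{i\rho t_\varphi}\varphi(z)\overline{\varphi(w)}\,d\varphi .$$
All estimates are uniform in $\chi$.

**2.2. Passing to the light cone.** Identify $\mathbf R^3$ and its dual with the real symmetric $2\times2$ matrices, and write $Z[v]=v^tZv$. Every positive definite $Z$ is uniquely $e^\tau Z_z$, where
$$Z_z=\frac1y\begin{pmatrix}x^2+y^2&x\\x&1\end{pmatrix},\qquad Z_{mz}=\frac{mZ_zm^t}{|\det m|}.$$
For $Z=e^\tau Z_z$, $W=e^{\tau'}Z_w$ and $v=(\cos\theta,\sin\theta)^t$ we have
$$e^{(-1/2+it)\tau}e^{(-1/2-it)\tau'}\Phi_t(z,w)=\frac1\pi\int_0^\pi Z[v]^{-1/2+it}W[v]^{-1/2-it}d\theta. \tag{2.4}$$
Indeed, the integrand is even and homogeneous of degree $-2$ in $v$, so the integral is invariant under $SL_2(\mathbf R)$. For $w=i$ it is the usual formula for $\Phi_t$.

Fix a smooth real function $b$ with compact support in the positive definite cone, such that $b(e^\tau Z_z)=1$ for $z\in\Omega$ and $|\tau|\le3$. Define
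$$f_\varphi(e^\tau Z_z)=b(e^\tau Z_z)\,e^{(-1/2+it_\varphi)\tau}\varphi(z).$$
Let $\mathcal C$ be the $\Lambda$-neighbourhood of the truncated cone $\{\lambda vv^t:\ |v|=1,\ \lambda\asymp T\}$.

**LEMMA 2.1.** *For $t\asymp T$ and $|v|=1$, the Fourier transform of $b(Z)Z[v]^{-1/2+it}$ is negligible at distance more than $\Lambda$ from the segment $\{\lambda vv^t:\lambda\asymp T\}$. For $t_\varphi\asymp T$, the Fourier transform of $f_\varphi$ is negligible outside $\mathcal C$.*

*Proof.* The gradient of $t\log Z[v]$ is $t\,vv^t/Z[v]$, so the first statement follows by partial integration.

For the second, take $g(t)=g_0(t-t_\varphi)$, where $g_0\ge0$ is the Fourier transform of a fixed smooth compactly supported function and $g_0\ge1$ on $[0,1]$. Then $H(t_\varphi)\ge1$ and
$$H(t_\varphi)\varphi(z)=\frac1{2\pi}\int_{\mathbb H}\Big(\int_{\mathbf R}g(t)\Phi_t(z,w)\,t\tanh(\pi t)dt\Big)\varphi(w)dw,$$
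where $w$ may be restricted to a compact set. By (2.4), up to a negligible error $f_\varphi$ is a superposition, of polynomially bounded mass, of functions $be^{i(t_\varphi-t)\tau}Z[v]^{-1/2+it}$ with $|t-t_\varphi|\le\Lambda^{1/2}$. The same partial integration applies to these. $\square$

**2.3. Wave packets.** Cover $\mathcal C$ by boundedly overlapping boxes of dimensions about $T\times(\Lambda T)^{1/2}\times\Lambda$, one for each direction $v$ in a maximal $(\Lambda/T)^{1/2}$-separated set. After rescaling, Theorem 1.1 of [G-W-Z] says that if $\widehat{f_v}$ is supported in the box of $v$, then
$$\Big\|\sum_vf_v\Big\|_{L^4(\mathbf R^3)}\lessapprox\Big\|\Big(\sum_v|f_v|^2\Big)^{1/2}\Big\|_{L^4(\mathbf R^3)}. \tag{2.5}$$

Take smooth functions adapted to the boxes whose squares sum to $1$ on $\mathcal C$, and expand in Fourier series on each box. We get functions $\psi_P$ with $\sum_P|\langle f,\psi_P\rangle|^2\ll\|f\|_2^2$ for all $f$, and with $f=\sum_P\langle f,\psi_P\rangle\psi_P$ if $\hat f$ is supported in $\mathcal C$.

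Each $\psi_P$ has a unit direction $v_P$ and satisfies $|\psi_P|\lessapprox T^{3/4}$. It is negligible outside a box $P$, called a *plank*. Up to factors $\Lambda^{O(1)}$, the side lengths of $P$ in the coordinates $Z[v_P]$, $v_P^tZv_P^\perp$, $Z[v_P^\perp]$ are $T^{-1}$, $T^{-1/2}$, $1$. Each point lies in $\lessapprox1$ planks of a given direction.

We keep only the $\lessapprox T^2$ planks meeting the support of $b$. For each of them we choose $Z_P\in P\cap\operatorname{supp}b$ and a real matrix $g_P$ with
$$Z_P=g_Pg_P^t,\qquad\det g_P>0,\qquad g_P^tv_P\parallel(1,0)^t .$$
The $g_P$ lie in a compact subset of $GL_2(\mathbf R)$. For $Z\in P\cap\operatorname{supp}b$ the entries of $g_P^{-1}Zg_P^{-t}=(Z_{ij})$ satisfy
$$Z_{11}-1\lessapprox T^{-1},\qquad Z_{12}\lessapprox T^{-1/2},\qquad Z_{22}\ll1. \tag{2.6}$$

For a matrix $A$ indexed by pairs of planks write $F_A(Z,W)=\sum A(P,P')\psi_P(Z)\overline{\psi_{P'}(W)}$, and put
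$$U(P,P'):=\int\chi(\varphi)\langle f_\varphi,\psi_P\rangle\overline{\langle f_\varphi,\psi_{P'}\rangle}\,d\varphi .$$
By Lemma 2.1, for $z,w\in\Omega$ and $|\tau|,|\tau'|\le3$ we have
$$F_U(e^\tau Z_z,e^{\tau'}Z_w)=e^{-(\tau+\tau')/2}K(z,w,\tau-\tau')+O(1). \tag{2.7}$$
Plancherel's formula on $\Gamma\backslash\mathbb H$, used for each $\tau$, gives $\|\int c(\varphi)f_\varphi d\varphi\|_2^2\ll\int|c|^2d\varphi$. Hence $U$ has bounded operator norm on $\ell^2$, and in particular
$$\sum_P|U(P,P')|^2\ll1,\qquad\sum_{P'}|U(P,P')|^2\ll1. \tag{2.8}$$

**LEMMA 2.2.** *If $|A(P,P')|\le\min(|U(P,P')|,V)$ for all $P,P'$, then*
$$\|F_A\|_{L^4(\mathbf R^6)}^4\lessapprox T^3V^{2/3}\sum_{P,P'}|A(P,P')|^2 .$$

*Proof.* By (2.5) we have $\|\sum c_P\psi_P\|_4^4\lessapprox T^3\int(\sum|c_P|^21_P)^2$. This remains true for $c_P$ in a Hilbert space: pair with a Gaussian vector and take expectations. We apply the scalar inequality in $Z$ and then the vector inequality in $W$. With $I(P_1,P_3)=T^{3/2}|P_1\cap P_3|$ we obtain
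$$\|F_A\|_4^4\lessapprox T^3\sum_{P_1,P_2}|A(P_1,P_2)|^2\sum_{P_3,P_4}|A(P_3,P_4)|^2I(P_1,P_3)I(P_2,P_4).$$

Fix $P_1,P_2$. Split the inner sum into dyadic ranges $1+T^{1/2}\angle(v_{P_1},v_{P_3})\asymp n$ and $1+T^{1/2}\angle(v_{P_2},v_{P_4})\asymp n'$. By symmetry assume $n\ge n'$. In such a range $\sum_{P_3}I(P_1,P_3)\lessapprox n$ and $\sum_{P_4}I(P_2,P_4)\lessapprox n'$, so the range contributes $\lessapprox V^2n^2$.

The linear forms $Z[v]$, $v^tZv^\perp$, $Z[v']$ have determinant $\asymp\sin^2\angle(v,v')$, so $I(P_1,P_3)\lessapprox n^{-2}$. By (2.8) the range therefore also contributes $\lessapprox n^{-2}n'\le1/n$. Finally, $\min(V^2n^2,1/n)\le V^{2/3}$. $\square$

## 3. Wave packet coefficients and integer matrices

The aim of this section is Lemma 3.2.

**3.1. Expansion in Hecke eigenvalues.**

**LEMMA 3.1.** *There are functions $G_h$ $(h\ne0)$, supported in $[T/2,3T]$, with the following properties.*

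*(i) $\chi(\varphi)=\sum_h\lambda_\varphi(h)G_h(t_\varphi)$ for every cusp form $\varphi$ of our basis.*

*(ii) $\sum_h\int|G_h(t)|^2dt\ll T$.*

*(iii) $k_h(r)=\frac1{2\pi}\int G_h(t)e^{-irt}dt$ and its derivatives are negligible when $|h|\cosh r\ge\Lambda T$.*

*Proof.* Let $f=\sum\chi(\varphi)\overline{c_\varphi}\,\varphi$, summed over cusp forms, so that $\|f\|^2\ll T^2$. Let $\mathcal F$ be the standard fundamental domain, and put $f_h(y)=\int_{x+iy\in\mathcal F}f(x+iy)e^{-2\pi ihx}dx$. Fix a smooth $\varpi$ supported in $[1/2,3]$ and equal to $1$ on $[1,2]$. Define
$$G_h(t)=\varpi(t/T)\cosh(\pi t/2)\int_0^\infty f_h(y)K_{it}(2\pi|h|y)\,y^{-3/2}dy .$$
Inserting (2.2) into $\chi(\varphi)\overline{c_\varphi}=\int_{\mathcal F}f\bar\varphi$ gives (i).

The Plancherel formula for the Kontorovich–Lebedev transform is
$$\int_0^\infty\Big|\int_0^\infty a(x)K_{it}(x)\frac{dx}x\Big|^2t\sinh(\pi t)\,dt=\frac{\pi^2}2\int_0^\infty|a(x)|^2\frac{dx}x .$$
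It gives $T\sum_h\int|G_h|^2\ll\sum_h\int|f_h|^2y^{-2}dy\le\|f\|^2$, which is (ii).

For (iii) we use the oscillatory integral $\cosh(\pi t/2)K_{it}(x)=\frac12\int\cos(x\sinh s)e^{its}ds$. It suffices to show that
$$\int\cos(x\sinh s)\,\hat\varpi(T(r-s))\,ds$$
is negligible for $x=2\pi|h|y\ge|h|$. Where $x\cosh s\ge\Lambda^{1/2}T$, each partial integration gains $T/(x\cosh s)$. Where $x\cosh s\le2\Lambda^{1/2}T$, we have $|r-s|\ge1$ and use the decay of $\hat\varpi$. Derivatives in $r$ are treated in the same way. $\square$

**3.2. Links.** Given planks $P,P'$, let $\mu=\det g_P/\det g_{P'}\asymp1$. For an integer matrix $m$ write
$$g_P^{-1}mg_{P'}=\begin{pmatrix}\alpha&\beta\\\gamma/\mu&\delta/\mu\end{pmatrix},\qquad x(m)=(\alpha,\delta)\in\mathbf R^2 .$$
Thus $\alpha\delta-\beta\gamma=\det m$. Replacing $(P,P',m)$ by $(P',P,\bar m)$ interchanges $\alpha$ and $\delta$, and multiplies $|\beta|$ and $|\gamma|$ by factors $\asymp1$.

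Let $\Lambda_1$ be a sufficiently large fixed power of $\Lambda$. A *label* is a pair $\omega=(h,r)$, with $h$ a nonzero integer and $r\in T^{-1}\mathbf Z$, such that the point
$$p(\omega)=\sqrt{|h|}\,\big(e^{-r/2},\ \operatorname{sgn}(h)e^{r/2}\big)$$
satisfies $|p(\omega)|\le\Lambda_1T^{1/2}$. We say that $\omega$ is *linked* to $(P,P')$ by $m$ if
$$\det m=h,\qquad|x(m)-p(\omega)|\le\Lambda_1\frac{|p(\omega)|}T,\qquad|\beta|,|\gamma|\le\Lambda_1\frac{|p(\omega)|}{T^{1/2}} . \tag{3.1}$$

For fixed $(P,P')$, a unit square of $\mathbf R^2$ contains $x(m)$ for $\lessapprox1$ integer matrices with $\beta,\gamma\lessapprox1$. A matrix links $\lessapprox1$ labels, since the larger of $|\alpha|,|\delta|$ determines $r$ up to $\lessapprox1/T$. Hence each label is linked by $\lessapprox1$ matrices, and
$$\text{each unit square contains }p(\omega)\text{ for }\lessapprox1\text{ linked labels.} \tag{3.2}$$

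**LEMMA 3.2.** *There are numbers $\kappa(\omega)\ge0$ and $e_P\ge0$, with $\sum_\omega\kappa(\omega)^2\lessapprox1$ and $\sum_Pe_P^2\lessapprox T^{3/2}$, such that for all $P,P'$*
$$|U(P,P')|\lessapprox\sum_{\omega\text{ linked to }(P,P')}\frac{\kappa(\omega)}{|p(\omega)|}+e_Pe_{P'}+T^{-1}.$$

*Proof.* Multiply $k_h(r)$ by a smooth function of $|h|\cosh r/(\Lambda T)$ that equals $1$ on $[0,1]$ and vanishes beyond $2$. Let $g_h$ be the Fourier transform of the product. By Lemma 3.1 (iii), $g_h-G_h$ is negligible on $\mathbf R$. So are $g_h(\pm i/2)$, because $k_h$ has frequencies $\asymp T$ and the cutoff has bounded derivatives.

We apply (2.3) to $g_h(t)e^{i\rho t}$, where $\rho=\tau-\tau'\ll1$, and sum over $0<|h|\le2\Lambda T$. Since $\cosh d(z,mw)\asymp\|m\|^2/|h|$, only matrices with $\|m\|^2\ll\Lambda T$ occur. We may now replace $g_h$ by $G_h$ again. We multiply by $b(Z)b(W)e^{-(\tau+\tau')/2}$ and integrate against $\overline{\psi_P(Z)}\psi_{P'}(W)$.

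*The spectral side.* Up to a negligible error this is $U(P,P')$ with $\chi$ replaced by $\chi^*(\varphi)=\sum_{|h|\le2\Lambda T}\lambda_\varphi(h)G_h(t_\varphi)$. On cusp forms $\chi^*-\chi$ is negligible. On the continuous spectrum, Cauchy–Schwarz and Lemma 3.1 (ii) give $\int|\chi^*|^2dt\lessapprox T^2$, so $\int|\chi^*-\chi|dt\lessapprox T^{3/2}$. The difference therefore contributes at most $e_Pe_{P'}$, where
$$e_P^2=\int|\chi^*-\chi|\,|\langle f_\varphi,\psi_P\rangle|^2dt .$$
As $\|f_\varphi\|_2\lessapprox1$, we have $\sum e_P^2\lessapprox T^{3/2}$.

*The geometric side.* Put
$$k_h^\sharp(r)=\int G_h(t)\,t\tanh(\pi t)e^{irt}dt,\qquad\kappa(h,r)=T^{-2}\sup_{|r'-r|\le\Lambda_1/T}|k_h^\sharp(r')| .$$
By Sobolev's inequality and Lemma 3.1 (ii), $\sum\kappa^2\lessapprox T^{-3}\sum_h\int|k_h^\sharp|^2\ll1$.

Consider the term of one matrix $m$ and insert (2.4). We split the integral over $v$ smoothly into the part where $|m^tv|\gg\sqrt{|h|}\,|v|$ and the part where $|m^tv|\ll\sqrt{|h|}\,|v|$. Taking $m^tv$ as the new variable turns the second part into the first for $(P',P,\bar m)$, with the sign of $r$ reversed. So it is enough to treat the first part.

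By homogeneity we may integrate over $v=g_P^{-t}(1,s)^t$, $s\in\mathbf R$. With $c=\gamma/\mu$ we have $m^tv=(\alpha+cs)v'$, where
$$v'=g_{P'}^{-t}(1,s')^t,\qquad s'=\frac{\beta+\delta s/\mu}{\alpha+cs}.$$
Up to a bounded factor the integrand is
$$\frac{G_h(t)\,t\tanh(\pi t)}{|\alpha+cs|}\Big(\frac{|h|}{(\alpha+cs)^2}\Big)^{it}Z[v]^{-1/2+it}\,W[v']^{-1/2-it}. \tag{3.3}$$
By Lemma 2.1, the integrations in $Z$ and $W$ allow us to restrict smoothly to $|s|,|s'|\ll\Lambda^2T^{-1/2}$. Then $(\alpha+cs)^2\gg|h|$.

Now fix $Z\in P$ and $W\in P'$. By (2.6), $Z[v]-1$ and $W[v']-1$ are $\lessapprox1/T$. The last two factors of (3.3) and the two new cutoffs have $j$th derivatives $\ll_j(\Lambda^CT^{1/2})^j$ in $s$ and $s'$ respectively.

Suppose that $|c|>\Lambda^{C+1}T^{-1/2}|\alpha|$, and use $u=\log|\alpha+cs|$ as the variable. We have
$$\mu s'=\frac\delta c-\frac h{c(\alpha+cs)},$$
so all derivatives of $s$ and $s'$ with respect to $u$ are $\ll|\alpha+cs|/|c|\ll\Lambda^{-C-1}T^{1/2}$. Each partial integration against $e^{-2itu}$ then gains $\Lambda^{-1}$, and the term is negligible.

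In the remaining case $\gamma\lessapprox|\alpha|T^{-1/2}$, and so $cs\lessapprox|\alpha|/T$. If the integral is not empty, then $\alpha^2\gg|h|$, and the relations
$$\delta=\frac h{\alpha+cs}+\gamma s',\qquad\beta=(\alpha+cs)s'-\frac{\delta s}\mu$$
give $\delta-h/\alpha\lessapprox|\alpha|/T$ and $\beta\lessapprox|\alpha|T^{-1/2}$. Let $r\in T^{-1}\mathbf Z$ be nearest to $\log(|h|/\alpha^2)$. Then $\omega=(h,r)$ is linked by $m$ or $-m$, and $|p(\omega)|\asymp|\alpha|$.

The $t$-integral of (3.3) is $\ll T^2\kappa(\omega)/|\alpha|$. The integrations in $s$, $Z$, $W$ give factors $\lessapprox T^{-1/2}$, $T^{-3/4}$, $T^{-3/4}$. So the term is $\lessapprox\kappa(\omega)/|p(\omega)|$, as required. $\square$

## 4. Estimate on the number of rows with a large coefficient

From now on
$$V=T^{-1/300},\qquad L=V^{-2}.$$
A label is *special* if $|p(\omega)|\le L$ and $\kappa(\omega)\ge V^3$.

**LEMMA 4.1.** *There is a set $\mathcal B$ of $\lessapprox T^2V$ planks such that for $P\notin\mathcal B$ and every $P'$*
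$$\sum_{\substack{\omega\text{ linked to }(P,P')\\\omega\text{ not special}}}\frac{\kappa(\omega)}{|p(\omega)|}\lessapprox V .$$

*Proof.* By (3.2), the labels with $|p(\omega)|\le L$ that are not special contribute $\lessapprox V^3L=V$. So we may restrict to one dyadic range $\ell<|p(\omega)|\le2\ell$ with $\ell\ge L$, and we must show that the sum of $\kappa$ over the linked labels is $\lessapprox V\ell$.

Partition this range by $O(\ell^2/L^2)$ squares $Q$ of side $L$. Let $\kappa_Q^2$ be the sum of $\kappa(\omega)^2$ over all labels with $p(\omega)\in Q$. We discard the labels with $\kappa(\omega)<V/\ell$ and the labels in squares with $\kappa_Q>L/(V\ell)$. By (3.2), the linked labels of the first kind have total weight $\lessapprox V\ell$. Those of the second kind have total weight $\lessapprox\sum L\kappa_Q\le V\ell\sum\kappa_Q^2\lessapprox V\ell$.

Let $\mathcal D$ be the set of remaining labels. It does not depend on $P,P'$. We put $P$ into $\mathcal B$ if for some $P'$
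$$\sum_{\omega\in\mathcal D\text{ linked to }(P,P')}\kappa(\omega)\ge\Lambda^{C_1}V\ell, \tag{4.1}$$
where $C_1$ is a large constant. It remains to count these planks.

Give a pair $\omega,\omega'\in\mathcal D$ lying in the same square the weight $\kappa(\omega)\kappa(\omega')$. Call $x\in\mathbf R^2$ *popular* if the pairs with $|p(\omega)-p(\omega')-x|\le2\Lambda_1^2T^{-1/2}$ have total weight at least $V^2$.

**CLAIM A.** The popular points can be covered by $\lessapprox L^2V^{-6}$ discs of radius $\lessapprox T^{-1/2}$.

*Proof of Claim A.* The total weight of all pairs is at most
$$\sum_{\kappa_Q\le L/(V\ell)}\Big(\frac\ell V\kappa_Q^2\Big)^2\le\frac{L^2}{V^4}\sum_Q\kappa_Q^2\lessapprox L^2V^{-4}.$$
Popular points at distance more than $4\Lambda_1^2T^{-1/2}$ use disjoint sets of pairs. So a maximal separated set of popular points gives the covering.

**CLAIM B.** If (4.1) holds, there are integer matrices $n_1,n_2$ with $\|n_i\|\lessapprox L$ and $\beta_i,\gamma_i\lessapprox1$, such that the points $x(n_i)=(\alpha_i,\delta_i)$ are popular and
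$$|\alpha_1\delta_2-\alpha_2\delta_1|>|\beta_1\gamma_2-\beta_2\gamma_1| . \tag{4.2}$$

*Proof of Claim B.* Choose a linking matrix $m(\omega)$ for every linked $\omega\in\mathcal D$. For an integer matrix $n$, let $c(n)$ be the total weight of the pairs of linked labels with $m(\omega)-m(\omega')=n$. By (4.1) and Cauchy–Schwarz over the squares,
$$\sum_nc(n)\gg\Lambda^{2C_1}V^2L^2 .$$
For fixed $n$ each label occurs in $\lessapprox1$ of these pairs, so $c(n)\lessapprox\sum\kappa^2\lessapprox1$. If $c(n)\ne0$, then $x(n)\ll L$ and $\beta,\gamma\lessapprox1$, which leaves $\lessapprox L^2$ matrices. Hence there are $\gtrapprox\Lambda^{2C_1}V^2L^2=\Lambda^{2C_1}L$ matrices $n$ with $c(n)\ge V^2$. For these, $x(n)$ is popular by (3.1). The powers of $\Lambda$ hidden in our notation do not depend on $C_1$.

Suppose that (4.2) fails for every two of these matrices. Then all the vectors $x(n)$ lie within $\lessapprox1$ of the line spanned by the longest one. They occupy $\lessapprox L$ unit squares, so there are $\lessapprox L$ such matrices. For large $C_1$ this is a contradiction.

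**CLAIM C.** Given $n_1,n_2$ and the discs of Claim A containing $x(n_1),x(n_2)$, there are $\lessapprox T^2L^{1/4}T^{-1/8}$ possibilities for $P$.

*Proof of Claim C.* Let $\xi=n_1\bar n_2$, $y_1=\beta_1\gamma_2$ and $y_2=\beta_2\gamma_1$. The diagonal entries of $g_P^{-1}\xi g_P$ are $\alpha_1\delta_2-y_1$ and $\alpha_2\delta_1-y_2$. They are different by (4.2), so $\xi$ is not scalar. We have
$$y_1+y_2=\alpha_1\delta_2+\alpha_2\delta_1-\operatorname{tr}\xi,\qquad y_1y_2=(\alpha_1\delta_1-\det n_1)(\alpha_2\delta_2-\det n_2).$$
The last two factors and the $y_i$ are $\lessapprox1$. So our data determine both symmetric functions up to $\lessapprox LT^{-1/2}$. Therefore the upper left entry of $g_P^{-1}\xi g_P$ lies in one of two fixed intervals of length $\lessapprox\vartheta:=L^{1/2}T^{-1/4}$.

With $v=v_P$, this entry equals
$$\frac{v^t\xi Z_Pv}{Z_P[v]}=v^t\xi v+q(v)\,\frac{v^tZ_Pv^\perp}{Z_P[v]},\qquad q(v)=v^t\xi v^\perp .$$
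Since $\xi$ is not scalar, $q$ is a nonzero integral quadratic form. Hence for $\vartheta\le a\le1$ there are $\lessapprox(aT)^{1/2}$ directions with $|q(v)|\le a$. A direction with $|q(v)|\ge a$ carries $\lessapprox T^{3/2}\vartheta/a$ admissible planks, and every direction carries $\lessapprox T^{3/2}$ planks. Dyadic summation over $a$ gives $\lessapprox T^2\vartheta^{1/2}$ planks, which is Claim C.

There are $\lessapprox L^8$ choices of $n_1,n_2$. Since $T^{-1/8}=V^{75/2}$, the three claims give
$$|\mathcal B|\lessapprox L^8\,(L^2V^{-6})^2\,T^2L^{1/4}T^{-1/8}=T^2V^{-73/2}T^{-1/8}=T^2V. \qquad\square$$

## 5. The contribution of short matrices

Put $\sigma=4-\frac1{500}$. The *content* of a subset of $\Omega\times\Omega$ is the infimum of $\sum r_i^\sigma$ over its coverings by balls of radii $r_i$. Define
$$S(Z,W)=\sum_{P\ni Z,\ P'\ni W}\ \sum_{\substack{\omega\text{ linked to }(P,P')\\\omega\text{ special}}}\frac{\kappa(\omega)}{|p(\omega)|}.$$

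**LEMMA 5.1.** *There is a set $\mathcal N\subset\Omega\times\Omega$ of content $\lessapprox T^{-\eta}$ such that*
$$S(e^\tau Z_z,e^{\tau'}Z_w)\lessapprox T^{\eta/2}$$
*for all $(z,w)\in(\Omega\times\Omega)\setminus\mathcal N$ and $|\tau|,|\tau'|\le3$.*

*Proof.* Write $Z=e^\tau Z_z$, $W=e^{\tau'}Z_w$ and $\rho=\tau-\tau'$.

*One matrix.* Fix $m$ of determinant $h$, and let $d=d(z,mw)$ and $d_*=\min(1,d)$. Suppose that $m$ links $(h,r)$ to $(P,P')$, where $Z\in P$ and $W\in P'$. We assume $r\le0$; otherwise we use $(P',P,\bar m)$.

By (3.1) and (2.6), the matrix $W^*=e^rmWm^t/|h|$ also satisfies (2.6) with respect to $g_P$. Hence
$$(Z-W^*)[v_P]\lessapprox T^{-1},\qquad\det(Zv_P,W^*v_P)\lessapprox T^{-1/2},\qquad\det(Z-W^*)\lessapprox T^{-1}. \tag{5.1}$$
The eigenvalues of $Z^{-1}W^*$ are $\lambda_\pm=e^{r-\rho\pm d}$. We have $\lambda_+\asymp1$, so $\lambda_+-\lambda_-\asymp d_*$. The third relation in (5.1) gives
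$$|r-\rho|-d\lessapprox T^{-1/2}\quad\text{in absolute value.} \tag{5.2}$$

Make a bounded change of coordinates, independent of $r$, after which $Z$ is the identity and $W^*$ is diagonal. If $\theta$ is the angle of $v_P$ in these coordinates, the first two relations in (5.1) become
$$|1-\lambda_--(\lambda_+-\lambda_-)\cos^2\theta|\lessapprox T^{-1},\qquad d_*|\sin2\theta|\lessapprox T^{-1/2}.$$
For each $r$ the first leaves $\lessapprox d_*^{-1/2}$ directions $v_P$. The second does not involve $r$, and leaves $\lessapprox d_*^{-1}$ directions altogether.

By (3.1), $v_{P'}$ is within $\lessapprox T^{-1/2}$ of the direction of $m^tv_P$. So $v_P$ determines $P$, $P'$ and $r$ up to $\lessapprox1$ choices. If $M(r)$ is the number of pairs $(P,P')$ belonging to $r$, we get $\sum_rM(r)^2\lessapprox d_*^{-3/2}$. By Cauchy–Schwarz, $m$ contributes to $S(Z,W)$ at most
$$\lessapprox A_h|h|^{-1/2}d_*^{-3/4},\qquad A_h^2:=\sum_r\kappa(h,r)^2 .$$

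*Multiples of one matrix.* Let $m$ be primitive of determinant $h$. All its integer multiples have the same $d$. Together they contribute $\lessapprox B_h|h|^{-1/2}d_*^{-3/4}$, where $B_h^2=\sum_{l\ge1}A_{l^2h}^2$. This is $\lessapprox T^{\eta/2}$ unless
$$d(z,mw)\le\theta_h:=\big(T^{-\eta/2}B_h|h|^{-1/2}\big)^{4/3}. \tag{5.3}$$
By the divisor bound $\sum B_h^2\lessapprox1$, so $\theta_h<1$.

Let $\mathcal N_1$ be the set where (5.3) holds for some $m$ with $B_h\ne0$. The divisor bound also shows that there are $\lessapprox R^2$ integer matrices of determinant $h$ and norm at most $R\le T$. Hence $\lessapprox|h|$ matrices can satisfy (5.3). Each of them gives a set covered by $O(\theta_h^{-2})$ balls of radius $\theta_h$. As $\sigma-2\ge3/2$, the content of $\mathcal N_1$ is
$$\lessapprox\sum_h|h|\theta_h^{3/2}=T^{-\eta}\sum_hB_h^2\lessapprox T^{-\eta}.$$

*Two matrices.* Let $\mathcal N_2$ be the set of $(z,w)$ at which, for some $\tau,\tau'$, two nonproportional matrices $m,m'$ contribute to $S$. There are $\lessapprox V^{-6}$ special labels, and $\lessapprox L^2$ matrices can link a given one. So there are $\lessapprox V^{-20}$ choices of $(m,r,m',r')$. Fix one, and put $z_1=m^{-1}z$, $z_2=m'^{-1}z$ and $d_i=d(z_i,w)$. By (5.2), for some choice of signs
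$$|d_1\pm d_2\pm(r-r')|\lessapprox T^{-1/2}. \tag{5.4}$$
We show that (5.4) defines a set of measure $\lessapprox L^4T^{-1/8}$.

Let $\xi=m\bar m'$, which is not scalar, and let $D=d(z_1,z_2)=d(z,\xi z)$. Write $z^*=z$ or $\bar z$ according to the sign of $\det\xi$. Then
$$2y\sqrt{|\det\xi|}\,\sinh(D/2)=|\xi_{21}zz^*+\xi_{22}z-\xi_{11}z^*-\xi_{12}| .$$
On the right is a nonzero polynomial in $x,y$ of degree at most two, with Gaussian integer coefficients. Since $|\det\xi|\le L^4$, the points $z$ with $D\le T^{-1/4}$ have measure $\ll LT^{-1/8}$.

Fix any other $z$. The points $w$ within $T^{-1/8}$ of the geodesic through $z_1,z_2$ have measure $\ll T^{-1/8}$. If $w$ is at distance $a>T^{-1/8}$ from this geodesic, the angle $\theta$ of the triangle $z_1wz_2$ at $w$ satisfies
$$\sin\theta=\frac{\sinh D\,\sinh a}{\sinh d_1\sinh d_2}\gg T^{-3/8}L^{-4}.$$
The map $w\mapsto(d_1,d_2)$ is at most two-to-one and has Jacobian $\sin\theta$. Also $d_1$ stays in an interval of bounded length. So (5.4) holds on a set of such $w$ of measure $\lessapprox L^4T^{-1/8}$, as asserted.

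Condition (5.4) persists on the $1/T$-neighbourhood of its solution set. Hence $\mathcal N_2$ is covered by $\lessapprox T^4V^{-20}L^4T^{-1/8}\le T^4V^9$ balls of radius $1/T$, and its content is $\lessapprox T^{-\eta}$. We take $\mathcal N=\mathcal N_1\cup\mathcal N_2$. $\square$

## 6. Conclusion

**6.1. The maximal estimate.**

**LEMMA 6.1.** *The set of $(z,w)\in\Omega\times\Omega$ with*
$$\sup_{|\rho|\le2}|K(z,w,\rho)|>T^{3/2+\eta} \tag{6.1}$$
*has content $\ll_{\Omega,\eta}T^{-\eta/2}$, uniformly in $\chi$.*

*Proof.* Add to $\mathcal B$ the $\lessapprox T^{3/2}/V$ planks with $e_P^2>V$. By Lemmas 3.2 and 4.1 there is a constant $C$ such that for $P,P'\notin\mathcal B$
$$|U(P,P')|\le\Lambda^C\Big(V+\sum_{\omega\text{ linked, special}}\frac{\kappa(\omega)}{|p(\omega)|}\Big). \tag{6.2}$$
Write $U=A_1+A_2+A_3$. Here $A_1$ consists of the entries with $P$ or $P'$ in $\mathcal B$, $A_2$ consists of the other entries of modulus at most $2\Lambda^CV$, and $A_3$ consists of the rest.

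By (2.8) all entries are bounded, $\sum|A_1|^2\lessapprox T^2V$ and $\sum|A_2|^2\lessapprox T^2$. So Lemma 2.2 gives, for $F=F_{A_1}+F_{A_2}$,
$$\|F\|_4^4\lessapprox T^5V^{2/3}. \tag{6.3}$$

For the entries of $A_3$ the sum in (6.2) dominates, so $|F_{A_3}|\lessapprox T^{3/2}S+1$. Suppose that $(z,w)\notin\mathcal N$ satisfies (6.1), with the supremum attained at $\rho$. By (2.7) and Lemma 5.1,
$$|F(e^{\rho+\tau}Z_z,e^\tau Z_w)|\ge T^{3/2}\qquad\text{for all }0\le\tau\le1 .$$

Take a maximal $1/T$-separated set of such pairs, with $J$ elements. Letting $\tau$ run over multiples of $1/T$, we get $\gg JT$ points of $\mathbf R^6$, at mutual distances $\gg1/T$, where $|F|\ge T^{3/2}$. The Fourier transform of $F$ is supported in a ball of radius $O(T)$. So the Plancherel–Pólya inequality gives $JT\cdot T^6\ll T^6\|F\|_4^4$, and by (6.3)
$$J\lessapprox T^4V^{2/3}=T^{4-1/450}.$$
The content of the set of these pairs is therefore $\lessapprox T^{1/500-1/450}\le T^{-\eta}$. Adding $\mathcal N$ and taking $\epsilon$ small enough finishes the proof. $\square$

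**6.2. Proof of Theorem 1.1.** We follow the reduction of [C-D], with content in place of measure. Let $X=2\cosh R$ with $n\le R\le n+1$, where $n\ge2$ is an integer, and let $\Delta=e^{-n/2}$.

Convolve the indicator functions of the discs of radii $R\pm\Delta$ with a smooth nonnegative radial bump of mass one and radius $\Delta$. This gives a majorant and a minorant of the indicator function of the disc of radius $R$. The Selberg transform $H_\Delta$ of the bump satisfies $H_\Delta(i/2)=1$. For real $t$ it satisfies $|H_\Delta(t)|\le1$ and $H_\Delta(t)\ll_A|\Delta t|^{-A}$.

By [C], (2.6) and Lemma 2.4, the transform of the disc of radius $R$ equals $2\pi(\cosh R-1)$ at $i/2$, is $O(Re^{R/2})$ for real $t$, and for $t\ge1$ equals
$$2\sqrt{2\pi\sinh R}\;t^{-3/2}\cos(Rt-3\pi/4)+O(e^{R/2}t^{-5/2}).$$
The modular group has no exceptional eigenvalues. So the pre-trace formula and (2.1) give, for $z,w\in\Omega$,
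$$|E(z,w,X)|\ll X^{1/2}\Big(n+\sum_\pm\ \sum_{T=2^j\le e^n}T^{-3/2}\sup_{|\rho|\le2}|K^\pm_{n,T}(z,w,\rho)|\Big), \tag{6.4}$$
where $K_{n,T}^\pm$ is formed with $\chi=(T/t_\varphi)^{3/2}H_\Delta(t_\varphi)e^{\pm int_\varphi}$ on $T\le t_\varphi<2T$.

By (2.1), the terms with $T\le e^{\eta n}$ contribute $O(X^{1/2+\eta})$. Let $\mathcal E_n$ be the union of the sets (6.1) for the remaining terms. By Lemma 6.1 its content is $\ll e^{-\eta^2n/2}$, which is summable. So the pairs lying in infinitely many $\mathcal E_n$ form a set of $\sigma$-dimensional Hausdorff measure zero. For every other pair in $\Omega\times\Omega$, (6.4) gives $E(z,w,X)\ll X^{1/2+\eta}\log X$.

The exponent $\sigma$ depends neither on $\eta$ nor on $\Omega$. Taking a countable union over $\eta\to0$ and over compact sets exhausting $\mathbb H$ proves Theorem 1.1. $\square$

**6.3. Proof of Theorem 1.2.** We derive (6.4) with the unit intervals $j\le t_\varphi<j+1$ in place of dyadic ones. Let $K_j$ be the kernel belonging to such an interval, with any $|\chi|\le1$. Put $a_i(\varphi,\varphi')=\int\varphi\overline{\varphi'}\,d\nu_i$ for $\varphi,\varphi'$ in the interval. Expanding the square and using Cauchy–Schwarz, we get
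$$\|K_j(\cdot,\cdot,0)\|_{L^2(\nu_1\times\nu_2)}^2\le\|a_1\|_2\|a_2\|_2 .$$

Let $H(t)=g_0(t-j)+g_0(-t-j)$, with $g_0$ as in the proof of Lemma 2.1, and let $\Pi(z,w)=\int H(t_\varphi)\varphi(z)\overline{\varphi(w)}d\varphi$. By positivity, $\|a_i\|_2^2\le\iint|\Pi|^2d\nu_id\nu_i$. From (2.3) and the standard bound $\Phi_t(z,w)\ll(1+|t|d(z,w))^{-1/2}$ we obtain
$$\Pi(z,w)\ll1+\sum_{\gamma\in\Gamma,\ d(z,\gamma w)\ll1}j\,\big(1+j\,d(z,\gamma w)\big)^{-1/2}.$$
The assumption on $\nu_i$ now gives $\|a_i\|_2^2\ll j\log(2j)$.

Expanding $e^{i\rho(t_\varphi-j)}$ in its power series, we conclude that $\sup_{|\rho|\le2}|K_j|$ has norm $\ll(j\log2j)^{1/2}$ in $L^2(\nu_1\times\nu_2)$. We sum this over $j\le e^n$ with the weights $j^{-3/2}$. Thus the supremum of $|E|$ over $n\le R\le n+1$ has norm $\ll e^{n/2}n^{3/2}$. Summation over $n$ gives the first assertion. The second follows from Chebyshev's inequality and the Borel–Cantelli lemma. $\square$
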